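# Aspherical block bundles that do not fiber

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct block bundles of closed aspherical topological manifolds that are not homotopy equivalent to fiber bundles, although the torsion obstructions of Farrell, Lück and Steimle vanish. Examples exist over every aspherical surface, and for all base dimensions $\ge 2$ and fiber dimensions $\ge 4$. Both bounds are optimal. The new obstruction is an intersection number of fixed sets, taken modulo four.

## Introduction

Farrell, Lück and Steimle [FLS10] attach to a map $f\colon M\to N$ of closed topological manifolds two torsion obstructions to fibering, $\Theta(f)$ and $\tau_{\rm fib}(f)$. These are complete for $N=S^1$ in high dimensions. The authors ask which further obstructions occur for aspherical $N$, and whether there are any when $M$ is aspherical too [FLS10, Questions 12.2 and 12.4]. We show that there are, even for block bundles.

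Say that $f$ *fibers up to homotopy equivalence* if $f\simeq p\circ h$, where $h\colon M\to E$ is a homotopy equivalence to a closed manifold and $p\colon E\to N$ is a locally trivial bundle. This is weaker than being homotopic to a bundle projection.

**Theorem 0.1.** *Let $N$ be a closed connected aspherical PL manifold and $d$ an integer. Assume one of the following.*

- (a) *$d\ge4$, and $y^2\neq0$ for some $y\in H^1(N;\mathbb F_2)$.*
- (b) *$d\ge5$, and $H^2(N;\mathbb Z)\otimes\mathbb F_2\ne0$.*
- (c) *$d\ge 2r+4$, and some connected $r$-sheeted cover $N'$ of $N$ has classes $y,y'\in H^1(N';\mathbb F_2)$ with $yy'\neq0$.*

*Then there are a closed aspherical manifold $M$ and a map $f\colon M\to N$ such that:*

1. *$f$ is a block bundle whose fiber is a closed connected aspherical $d$-manifold;*
2. *$\Theta(f)$, $\tau_{\rm fib}(f)$ and the parametrized Wall obstruction of [DWW] vanish;*
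3. *$f$ does not fiber up to homotopy equivalence.*

The condition on $N$ in (a) holds for non-orientable surfaces and their products with tori. The one in (b) holds for all surfaces, and whenever $b_2(N)>0$. The one in (c) holds for some $r$ whenever $\dim N\geq2$ and $\pi_1(N)$ is good in the sense of Serre, for instance for all aspherical $3$-manifolds. There are no examples with $\dim N\le1$ or $d\le3$. We do not obtain examples over every aspherical base; see Section 7.

The construction also has consequences for a single manifold.

**Theorem 0.2.**

1. *For every $d\ge4$ there are a closed aspherical $d$-manifold $F$ and an element of order two in $\operatorname{Out}(\pi_1F)$ which is induced by a homeomorphism, but by no homeomorphism whose square is isotopic to the identity.*
2. *For every $d\ge5$ there are a closed aspherical $d$-manifold $F$ and a central element of $\pi_1F$ which is not the trace of any loop of homeomorphisms based at the identity.*

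The obstruction arises in the following way. A non-trivial deck transformation $g$ of a fiber has no fixed points. In a fiber bundle, the Thom class of the diagonal therefore lifts to cohomology relative to the graph of $g$, and the lift obeys the usual formula for Steenrod squares. We build an involution on a finite model of the fiber with two lifts $\sigma$ and $\sigma g$ whose fixed sets have intersection number two. This number produces a non-zero $Sq^1$ on fixed sets, and the localization theorem converts it into a violation of the formula for $Sq^2$.

Earlier results for aspherical bases concern approximate and block fibering [FJ, Theorem 10.7], [FLS18]. Steimle [St] solved the problem of fibering after multiplication with a disc. It is pointed out in [FLS18] that genuine bundles lead to obstructions in higher Whitehead groups, but we know of no earlier aspherical block bundle shown not to fiber. The recent preprints [O1], [O2] announce failures of manifold realization and of Borel rigidity in dimension four. Those phenomena are specific to four-dimensional fibers, obstruct block fibering as well, and are not used here.

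Block and Weinberger [BW] and Cappell, Weinberger and Yan [CWY] found aspherical manifolds lacking the expected involutions and circle actions. Theorem 0.2 excludes even the weakest versions of such actions up to isotopy. We borrow from these papers the plan of closing up an exotic involution aspherically and then taking a mapping torus; their obstruction, which lies in UNil, is different. The use of the diagonal follows work of Klein and Naef [KN], and our linking numbers are in the spirit of Sakuma's polynomial [Sa].

The sections are:

1. Cohomology near the diagonal
2. The obstruction
3. Linked fixed spheres
4. Closing up by reflections
5. Block bundles
6. Proofs of the main theorems
7. Sharpness and open questions

## 1. Cohomology near the diagonal

In this section we derive a condition that all bundles of closed aspherical manifolds satisfy.

Coefficients are in $\mathbb F_2$ unless stated otherwise, and $Sq$ is the total square. Complexes with group actions are barycentrically subdivided, so they are order complexes of posets. Products are triangulated by the product poset. Fixed sets and graphs of group elements are then subcomplexes. Distances are measured in the $1$-skeleton.

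**Definition 1.1.** A *dihedral datum* of dimension $d$ consists of:

- a finite connected aspherical complex $\mathcal K$ with fundamental group $\pi$ and universal cover $\mathcal U$, such that $H^*_c(\mathcal U;\mathbb Z)$ is $\mathbb Z$ concentrated in degree $d$;
- an action of a finite group $G$ on $\mathcal K$ and a lift of it to $\mathcal U$, so that $\Gamma=\pi\rtimes G$ acts on $\mathcal U$;
- a non-zero $w\in H^1(G)=\operatorname{Hom}(G,\mathbb Z/2)$ and an element $1\ne g\in\pi$ with $\gamma g\gamma^{-1}=g^{(-1)^{w(\gamma)}}$ for all $\gamma\in G$.

Let $G$ act on $P=\mathcal U\times\mathcal U$ by
$$\gamma(x,y)=\begin{cases}(\gamma x,\gamma y)&w(\gamma)=0,\\ (\gamma y,\gamma x)&w(\gamma)=1.\end{cases}$$
The graph $\Delta_g=\{(x,gx)\}$ is invariant. Let $P_R$ be the full subcomplex on the vertices $(x,y)$ with $\operatorname{dist}(x,y)>R$. For subcomplexes $Q'\subset Q\subset P$ put
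$$\mathcal H^*(Q,Q')=\operatorname{colim}_R H^*\bigl(Q,\,Q'\cup(Q\cap P_R)\bigr).$$
This is the cohomology of the cochains supported within bounded distance of the diagonal.

Suppose that $Q,Q'$ are invariant and that $\widehat B\to B$ is a principal $G$-bundle over a connected complex of finite type. Define $\mathcal H_B^*(Q,Q')$ by applying $-\times_G\widehat B$ before taking cohomology. These groups are $H^*(B)$-modules with Steenrod squares, exact sequences of pairs and Serre spectral sequences, since all of these pass to the colimit. Classes in $H^*(G)$ keep their names when pulled back to $B$.

The next lemma uses the coefficient modules of [KR].

**Lemma 1.2.** *Let $\Lambda$ be $\mathbb F_2$ or $\mathbb Z/4$. Let a group $\Pi$ act freely and cocompactly on a $\Lambda$-acyclic complex $L$, with $H_c^*(L;\Lambda)\cong\Lambda$ concentrated in degree $n$. Let $\Pi'\le\Pi$ act freely and cocompactly on a $\Lambda$-acyclic complex $L'$. Then the $j$-th cohomology of the cochains on $L$ supported within bounded distance of a $\Pi'$-orbit is the locally finite homology $H^{lf}_{n-j}(L';\Lambda)$.*

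*Proof.* The cochains form the complex $\operatorname{Hom}_\Pi(C_*(L),\mathcal F)$, where $\mathcal F$ is induced from the $\Pi'$-module $\Lambda^{\Pi'}$ of all functions on $\Pi'$. The group $\Pi$ is a Poincaré duality group of dimension $n$ over $\Lambda$ [Bi]. Twisting $\Lambda^{\Pi'}$ by a character does not change its isomorphism type. Duality and Shapiro's lemma give
$$H^j(\Pi;\mathcal F)\cong H_{n-j}(\Pi';\Lambda^{\Pi'})=H^{lf}_{n-j}(L';\Lambda).\qquad\square$$

Applied to the diagonal subgroup of $\pi\times\pi$, the lemma shows that $\mathcal H^*(P)$ is $\mathbb F_2$ concentrated in degree $d$.

For $\gamma\in\Gamma$, the centralizer $C_\pi(\gamma)$ acts cocompactly on $\{x:\operatorname{dist}(x,\gamma x)\le R\}$. Indeed, moving such a vertex $x$ into a fixed finite set conjugates $\gamma$ into a fixed finite set. So on the graph of $\gamma$, "near the diagonal" means "near a $C_\pi(\gamma)$-orbit".

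We say that the datum has *excess* $c\geq 0$ if $\mathcal H^*(\Delta_g)$ is $\mathbb F_2$ concentrated in degree $d-1-c$. If $C_\pi(g)=\langle g\rangle$, then Lemma 1.2 with $L'=\mathbb R$ shows that the excess is zero.

For a datum of excess $c$, the modules $\mathcal H_B^*(P)$ and $\mathcal H_B^*(\Delta_g)$ are free on generators $U$ and $V$, of degrees $d$ and $d-1-c$. If $U$ restricts to zero on $\Delta_g$, then $\mathcal H_B^*(P,\Delta_g)$ is free on a lift $u$ of $U$ and on $v=\delta V$. The other lifts of $U$ are $u+\lambda v$ with $\lambda\in H^c(B)$.

By a *manifold bundle* we mean a locally trivial bundle with compact fiber $F'$ such that some $F'\times\mathbb R^n$ is a manifold without boundary. Every bundle projection between closed manifolds is one.

**Proposition 1.3.** *Let $B$ be a finite connected complex. Suppose that $\mathcal K\times_G\widehat B\to B$ is fiber homotopy equivalent to a manifold bundle $E\to B$. Then $U$ has a lift $u'\in\mathcal H_B^d(P,\Delta_g)$ with $Sq\,u'=a'u'$ for some $a'\in H^*(B)$.*

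*Proof.* The principal $\Gamma$-covering $\mathcal U\times\widehat B\to\mathcal K\times_G\widehat B$ corresponds to a principal $\Gamma$-covering $\widetilde E\to E$. The space $\widetilde E$ is a bundle over $\widehat B$ with contractible fiber $\widetilde F'$. The equivalence lifts to a $\Gamma$-map $\psi\colon\mathcal U\times\widehat B\to\widetilde E$ over $\widehat B$, which is proper because both actions are proper and cocompact.

Let $P'=(\widetilde E\times_{\widehat B}\widetilde E)/G$, where $G$ acts by the same rule as on $P$. Let $\Delta\subset P'$ be the diagonal. The pair $(P',P'-\Delta)$ is a bundle over $B$. Its fiber has cohomology $\mathbb F_2$, concentrated in degree $d$, and the generator restricts on a slice $\{x\}\times\widetilde F'$ to a generator of $H^d_c(\widetilde F')$. For manifolds this is the Thom isomorphism for the diagonal; in general apply it to $\widetilde F'\times\mathbb R^n$ and use the Künneth formula. Thus $H^*(P',P'-\Delta)$ is free over $H^*(B)$ on one class $U'$, and $Sq\,U'=a'U'$ for some $a'$.

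By properness and cocompactness, $\psi(x,b)=\psi(y,b)$ implies a uniform bound on $\operatorname{dist}(x,y)$. Moreover $g$ acts freely on $\widetilde E$. So for large $R$ the map $\psi\times\psi$ sends $(\Delta_g\cup P_R)\times_G\widehat B$ into $P'-\Delta$. Let $u'$ be the pullback of $U'$. It is non-zero in $H_c^d(\{x\}\times\mathcal U)$, so it lifts $U$. $\square$

## 2. The obstruction

In this section we express the condition of Proposition 1.3 in terms of fixed sets.

**Definition 2.1.** A dihedral datum is *regular* if:

- $\mathcal K$ is homotopy equivalent to a closed manifold $F$, and $C_\pi(g)=\langle g\rangle$;
- for every involution $\iota\in G$ with $w(\iota)=1$, the fixed sets $\mathcal U^\iota$ and $\mathcal U^{\iota g}$ are contractible manifolds whose dimensions add up to $d$.

For such $\iota$, bounded neighborhoods of the two fixed sets have bounded intersection. To see this, note that a point near both is moved a bounded distance by $g$. So it lies near some $g^nx_0$, where $x_0$ is a base point. But
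$$\operatorname{dist}(g^nx_0,\iota g^nx_0)=\operatorname{dist}(g^{2n}x_0,\iota x_0)\to\infty\quad\text{as }|n|\to\infty .$$
The images of $\mathcal U^\iota$ and $\mathcal U^{\iota g}$ in $\widetilde F$ are therefore locally finite cycles with a well-defined *intersection number* $\ell(\iota)\in\mathbb Z$, up to sign.

**Lemma 2.2.** *In this situation put $p=\dim\mathcal U^{\iota g}$. For $\Lambda=\mathbb F_2$ and $\Lambda=\mathbb Z/4$, both $\mathcal H^*(P^\iota;\Lambda)$ and $\mathcal H^*(\Delta_g^\iota;\Lambda)$ are $\Lambda$ concentrated in degree $p$. The restriction map between them is multiplication by $\pm\ell(\iota)$.*

*Proof.* The set $P^\iota$ is the graph of $\iota$, which we identify with $\mathcal U$. Apply Lemma 1.2 with $\Pi'=C_\pi(\iota)$ and $L'=\mathcal U^\iota$. This computes the first group, and shows that its generator is Poincaré dual to the cycle $\mathcal U^\iota$.

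Under our identification $\Delta_g^\iota$ becomes $\mathcal U^{\iota g}$, and the support condition on it is compactness. So the second group is $H^*_c(\mathcal U^{\iota g};\Lambda)$. Evaluating the dual of $\mathcal U^\iota$ on $\mathcal U^{\iota g}$ gives the intersection number. $\square$

For an involution $\iota\in G$ write $H^*(B\langle\iota\rangle)=\mathbb F_2[t]$ and $\mathcal H_\iota=\mathcal H_{B\langle\iota\rangle}$. The restriction
$$\mathcal H_\iota^*(Q,Q')\to\mathcal H^*(Q^\iota,Q'^\iota)[t]$$
is bijective in all sufficiently high degrees. This is the localization theorem [Br, Chapter VII], applied for each $R$ with a bound depending only on $\dim P$. In particular, the restriction is injective when its source is free.

**Lemma 2.3.** *Consider a datum of excess $c$. Let $\iota$ be an involution for which the conclusion of Lemma 2.2 holds with an even integer $\ell$, and put $\nu=d-p$. Over $B\langle\iota\rangle$, the class $U$ has a lift $u_\iota$ with*
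$$Sq\,u_\iota=(1+t)^\nu\bigl(u_\iota+\tfrac\ell2\,t^{c+1}v\bigr),\qquad Sq\,v=(1+t)^{\nu-c-1}v .$$

*Proof.* The restriction $\mathcal H^*(P^\iota)\to\mathcal H^*(\Delta_g^\iota)$ is zero, so $U$ restricts to zero by injectivity. The group $\mathcal H^*(P^\iota,\Delta_g^\iota)$ has a basis $\alpha,\beta$ in degrees $p$ and $p+1$. By the exact sequence with $\mathbb Z/4$ coefficients, $\alpha$ lifts to $\mathbb Z/4$ exactly when $4$ divides $\ell$. Hence
$$Sq\,\alpha=\alpha+\tfrac\ell2\beta,\qquad Sq\,\beta=\beta .$$

On the fixed set, $v$ restricts to $\beta t^{\nu-c-1}$, and a lift of $U$ restricts to $\alpha t^\nu+\epsilon\beta t^{\nu-1}$ with $\epsilon\in\mathbb F_2$. Adding $\epsilon t^cv$ gives a lift $u_\iota$ that restricts to $\alpha t^\nu$. Now apply the Cartan formula and injectivity. $\square$

**Lemma 2.4.** *Consider a regular datum and an involution $\iota$ with $w(\iota)=0$. Over $B\langle\iota\rangle$, the class $U$ restricts to zero on $\Delta_g$. Moreover there is $\nu$ such that $Sq\,x=(1+t)^\nu x$ for all $x\in\mathcal H^d_\iota(P,\Delta_g)$.*

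*Proof.* By Smith theory, $\mathcal U^\iota$ is $\mathbb F_2$-acyclic and $H_c^*(\mathcal U^\iota)$ is one-dimensional, say in degree $p$. The group $C_\pi(\iota)$ contains $g$ and acts freely and cocompactly on $\mathcal U^\iota$. Here $P^\iota=\mathcal U^\iota\times\mathcal U^\iota$, and $\Delta_g^\iota$ is the graph of $g$ on $\mathcal U^\iota$.

By Lemma 1.2, $\mathcal H^*(P^\iota)$ and $\mathcal H^*(\Delta_g^\iota)$ are concentrated in degrees $p$ and $p-1$. So the restriction between them vanishes, and $\mathcal H^*(P^\iota,\Delta_g^\iota)$ is concentrated in degree $p$. Both claims follow by injectivity, with $\nu=d-p$. $\square$

**Theorem 2.5.** *Consider a regular datum in which all $\ell(\iota)$ are even. Assume that $G$ and $\ker w$ are generated by involutions, and that $H^2(G)$ is detected on subgroups of order two.*

1. *There is a unique $o\in H^2(G)$ whose restriction to a subgroup $\langle\iota\rangle$ of order two is non-zero exactly when $w(\iota)=1$ and $\ell(\iota)\equiv2\pmod 4$.*
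2. *Let $B$ be a finite connected complex with $w\ne0$ in $H^1(B)$. If $\mathcal K\times_G\widehat B\to B$ is fiber homotopy equivalent to a manifold bundle, then $o=0$ in $H^2(B)$.*

*Proof.* (1) Work over $BG$. The restriction of $U$ lies in $H^1(G)V$ and vanishes on all involutions, so it is zero. Write $Sq\,U=aU$ and $Sq\,v=bv$, with homogeneous components $a_i$ and $b_i$. Lemmas 2.3 and 2.4 give $a_1+b_1=w$.

For a lift $u$ of $U$, write $Sq^1u=a_1u+o_1v$. By Lemma 2.4, $o_1$ vanishes on $\ker w$, so $o_1\in\{0,w\}$. Replacing $u$ by $u+v$ adds $w$ to $o_1$. Choose the lift with $o_1=0$ and define $o$ by
$$Sq^2u=a_2u+o\,v .$$

If $w(\iota)=0$, then $o$ vanishes on $\langle\iota\rangle$ by Lemma 2.4. If $w(\iota)=1$, then Lemma 2.3 gives
$$Sq\bigl(u_\iota+\tfrac\ell2v\bigr)=(1+t)^\nu\bigl(u_\iota+\tfrac\ell2v\bigr)+\tfrac\ell2(1+t)^{\nu-1}t^2v .$$
So $u$ restricts to $u_\iota+\frac\ell2v$, and $o$ restricts to $\frac\ell2t^2$. Uniqueness follows from the detection hypothesis.

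(2) Take $u'$ and $a'$ from Proposition 1.3. Mapping to $\mathcal H_B^*(P)$ shows that $a'=a$. We cannot have $u'=u+v$, since $Sq^1(u+v)=a_1(u+v)+wv$ and $w\neq0$. Thus $u'=u$, and $o\,v=0$. $\square$

Mapping tori give a second obstruction, which also sees integral classes.

**Theorem 2.6.** *Consider a regular datum with $G=\langle\sigma\rangle\cong\mathbb Z/2$ and $\ell(\sigma)\equiv2\pmod4$. Let $S\to B_0$ be the circle bundle of an oriented plane bundle over a finite connected complex, with mod $2$ Euler class $e$. If $\mathcal K\times_{\mathbb Z/2}S\to B_0$ is fiber homotopy equivalent to a manifold bundle, then $e$ is the square of a class in $H^1(B_0)$.*

*Proof.* The fiber is the mapping torus $\mathcal K'=\mathcal K\times_{\mathbb Z/2}S^1$. Pull back to $B=S/\{\pm1\}$. The result is $\mathcal K'\times_{\mathbb Z/2}S\to B$, where $\mathbb Z/2$ acts on $\mathcal K'$ through $\sigma$ on $\mathcal K$.

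Let $\sigma$ and $g$ act on the first factor of the universal cover $\mathcal U\times\mathbb R$. This gives a dihedral datum of dimension $d+1$. Its sets $\Delta_g$, $P^\sigma$ and $\Delta_g^\sigma$ are the products of the old ones with the diagonal of $\mathbb R^2$, and the support conditions on them involve only the first factor. So the new datum has excess one and satisfies the conclusion of Lemma 2.2 with the same $\ell$.

By Proposition 1.3 and Lemma 2.3, there is $\lambda\in H^1(B)$ such that $u'=u_\sigma+\lambda v$ satisfies $Sq\,u'=(1+w)^\nu u'$. Comparing coefficients of $v$ and cancelling $(1+w)^{\nu-2}$ gives
$$\lambda+\lambda^2=(1+w^2)(\lambda+w^2).$$
Hence $\lambda^2=w^2$ and $\lambda w^2=0$.

The ring $H^*(B)$ is free over $H^*(B_0)$ on $1$ and $w$, and $w^2=e$. Write $\lambda=\epsilon w+\lambda_0$ with $\lambda_0\in H^1(B_0)$. If $e\neq0$, then $\lambda e=0$ forces $\epsilon=0$, and so $e=\lambda_0^2$. $\square$

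## 3. Linked fixed spheres

In this section we construct the exotic actions on which all examples are based.

Let either $k=2$ and $T=1$, or $k=3$ and $T=\langle\tau\rangle\cong\mathbb Z/2$. Put
$$D_\infty=\langle g,\sigma\mid\sigma^2,(\sigma g)^2\rangle,\qquad \mathcal D=D_\infty\times T,\qquad G_0=\mathcal D/\langle g\rangle=\langle\sigma\rangle\times T.$$
Call the elements of $\mathcal D$ outside $\langle g\rangle\times T$ *reflections*.

**Proposition 3.1.** *There is a smooth oriented $(2k-1)$-manifold $\widetilde Z_0$ with a smooth proper cocompact $\mathcal D$-action such that:*

1. *$\widetilde Z_0$ has the integral homology of $S^{2k-2}$, the element $g$ preserves orientation, and $G_0$ acts effectively on $Z_0=\widetilde Z_0/\langle g\rangle$;*
2. *the fixed set $A_\iota$ of every reflection $\iota$ is a standard $(k-1)$-sphere;*
3. *$\operatorname{lk}(A_\sigma,A_{\sigma g})=\pm2$, and $\operatorname{lk}(A_{\sigma\tau},A_{\sigma\tau g})=0$ if $k=3$.*

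*Proof.* Start with $Y=\mathbb R\times S^{2k-2}$, with coordinates $(t;s,x,y)$, where $s\in\mathbb R$ and $x,y\in\mathbb R^{k-1}$. Let $g$ add $1$ to $t$, and put
$$\sigma(t;s,x,y)=(-t;s,x,-y).$$
For $k=3$, let $\tau$ change the signs of $x_2$ and $y_2$. Write $\sigma'=\sigma g$. Every reflection $\iota$ fixes a $(k-1)$-sphere $A_\iota$ in one level of $t$. Spheres in different levels have linking number zero. We shall do surgery on an invariant link disjoint from these spheres.

*Three small spheres.* Use $(t,x,y)$ as coordinates near the point with $t=0$ and $s=1$. For small $\varepsilon>0$, orient the $T$-invariant sphere
$$h_1=\{\,y=x,\ (t-\varepsilon)^2+|x|^2=4\varepsilon^2\,\}.$$
The flat disc that it bounds meets each of $\sigma h_1$, $A_\sigma$ and, for $k=3$, $A_{\sigma\tau}$ transversally in one point. Let $h_0$ be the translate of $h_1$ by $-\frac12$ in the $t$-direction. Then
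$$\operatorname{lk}(h_0,\sigma'h_0)=\pm1,\qquad\operatorname{lk}(h_0,A_{\sigma'})=\pm1 .$$

Put $h_2=\mu h_1$, where $\mu(t;s,x,y)=(t;-s,(-1)^kx,y)$. The map $\mu$ commutes with $\mathcal D$. It reverses the orientations of $Y$ and $A_\sigma$, and preserves that of $A_{\sigma\tau}$. So the cycle $h=h_1+h_2$ satisfies
$$\operatorname{lk}(h,\sigma h)=0,\qquad\operatorname{lk}(h,A_\sigma)=\pm2,\qquad\operatorname{lk}(h,A_{\sigma\tau})=0 .$$
Translates of the $h_i$ near different points lie in disjoint balls and do not link.

*The band sum.* Join $h_0$ to $h_1$, and $h_1$ to $h_2$, by arcs in the $3$-manifold $Y^T$. By general position, the $D_\infty$-translates of these arcs are embedded and pairwise disjoint. They miss all $A_\iota$ and meet the translates of the $h_i$ only in their end points.

Thicken each arc to a thin $T$-invariant band $[0,1]\times D^{k-1}$. This requires a normal field tangent to $Y^T$ and, for $k=3$, a second field in the $(-1)$-eigenspace of $\tau$. Each field lies in a plane bundle, so it can be prescribed at both ends. We can therefore form the band sum $C=h_0\#h_1\#h_2$ compatibly with orientations. It is a $T$-invariant sphere with pairwise disjoint $D_\infty$-translates. Linking numbers add under band sums, so for $\gamma\in D_\infty$:

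- for $\gamma\neq1$, $\operatorname{lk}(C,\gamma C)$ is $\pm1$ if $\gamma=\sigma'$, and $0$ otherwise;
- $\operatorname{lk}(\gamma C,A_{\sigma'})$ is $\pm1$ if $\gamma\in\{1,\sigma'\}$, and $0$ otherwise;
- $\operatorname{lk}(\gamma C,A_\sigma)$ is $\pm2$ if $\gamma\in\{1,\sigma\}$, and $0$ otherwise;
- for $k=3$, $\operatorname{lk}(\gamma C,A_{\sigma\tau})=0$.

*The framing.* For $k=2$, give $C$ the zero framing.

For $k=3$, the involution $\tau$ acts on $C\cong S^2$ as a reflection. Over the equator, the normal bundle splits into trivial eigenbundles of ranks two and one. Since $\pi_1SO(2)\to\pi_1SO(3)$ is onto, we can frame them so that the framing extends over one hemisphere. Extend it over the other hemisphere by equivariance. A framed parallel copy has linking number zero with $C$, because linking of $2$-spheres in dimension five is antisymmetric.

*The surgery.* Let $\widetilde Z_0$ be the result of equivariant surgery on all $\gamma C$. The added pieces have stabilizer $T$, so the fixed sets of reflections do not change. This proves (2), and the action remains effective.

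The manifold $\widetilde Z_0$ bounds the manifold $\Omega$ obtained by attaching $k$-handles to $\mathbb R\times D^{2k-1}$. The module $H_k(\Omega)$ is free of rank two over $\mathbb Z[g^{\pm1}]$. The map $H_k(\Omega)\to H_k(\Omega,\widetilde Z_0)$ is given by the linking matrix. That is a signed permutation matrix, pairing $\gamma C$ with $\gamma\sigma'C$, so the map is bijective. By duality, the only other non-zero relative group is $H_{2k-1}(\Omega,\widetilde Z_0)\cong\mathbb Z$. The exact sequence of the pair proves (1).

In the link complement, $A_\sigma$ is homologous to a sum of the meridians of $C$ and $\sigma C$, with coefficients $\pm2$. Up to sign, these meridians are homologous to parallel copies of $\sigma'C$ and $\sigma\sigma'C$, which bound discs in the added pieces. Therefore
$$\operatorname{lk}_{\widetilde Z_0}(A_\sigma,A_{\sigma'})=\operatorname{lk}_Y(A_\sigma,A_{\sigma'})\pm2\operatorname{lk}_Y(\sigma'C,A_{\sigma'})\pm2\operatorname{lk}_Y(\sigma\sigma'C,A_{\sigma'})=\pm2 .$$
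Finally, $A_{\sigma\tau}$ is null-homologous in the link complement. So its linking number with $A_{\sigma\tau g}$ remains zero. $\square$

## 4. Closing up by reflections

In this section we turn Proposition 3.1 into regular dihedral data. We need two results of surgery theory. Both are among the main results of Davis and Hillman [DH].

**Theorem 4.1.**

1. *Consider a homotopy equivalence of compact aspherical $n$-manifolds which is a homeomorphism on the boundary. Assume that $n=4$ and the fundamental group is $\mathbb Z$, or that $n\ge5$ and the fundamental group satisfies the Farrell–Jones conjecture in $K$- and $L$-theory. Then the equivalence is homotopic relative to the boundary to a homeomorphism.*
2. *Let $n\ge4$. Suppose a closed $(n-1)$-manifold has an infinite cyclic cover with the homology of $S^{n-2}$. Then it bounds a compact aspherical manifold with fundamental group $\mathbb Z$ which induces this cover.*

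We apply (1) only to finite free products of finitely generated torsion-free virtually abelian groups. These satisfy the Farrell–Jones conjecture and have trivial Whitehead groups; see [FLS18, Section 2].

Fix $r\ge1$ and $m\ge2(r-1)$, and put $d=2k+m$. Let
$$H=G_0\wr\Sigma_r,\qquad J=G_0\wr\Sigma_{r-1},\qquad G=G_0\times J\le H .$$
Thus $G$ is the stabilizer of the first letter. Let $w\colon G\to\langle\sigma\rangle$ be the projection. We build an $H$-polyhedron $K$ containing a closed $(d-1)$-manifold $Z$. We also build a compact manifold $X$ with boundary $Z$, and a non-equivariant homotopy equivalence $\kappa\colon K\to X$ relative to $Z$.

*Step 1.* Triangulate $\widetilde Z_0$ equivariantly. Let $\widetilde K_0$ be the mapping cylinder of an equivariant simplicial map $\widetilde Z_0\to\mathbb R$, with a collar on $\widetilde Z_0$. The fixed set of a reflection $\iota$ is the cone on $A_\iota$, which is a $k$-disc.

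Theorem 4.1(2) gives a manifold $X_0\simeq S^1$ with boundary $Z_0$. The identity of $Z_0$ extends to a homotopy equivalence $\widetilde K_0/\langle g\rangle\to X_0$. Using collars, arrange that only $Z_0$ is mapped to the boundary.

*Step 2.* Let $J$ act faithfully on $\mathbb R^m$ by signed permutation matrices. Let $g$ act on $\mathbb R^m$ by $-1$, and let $\sigma$ and $T$ act trivially. Then $\mathcal D\times J$ acts on $\widetilde K_0\times\mathbb R^m$. Put
$$K_1=(\widetilde K_0\times\mathbb R^m)/(\mathbb Z^m\rtimes\langle g\rangle),$$
and define $Z_1$ and $X_1$ in the same way. The group $G$ acts on $K_1$, and its action on $Z_1$ is effective.

*Step 3.* If $r=1$, put $(K,Z,X)=(K_1,Z_1,X_1)$. If $r>1$, the space $H\times_GK_1$ has $r$ components, and its boundary contains free $H$-orbits of small discs. Along such discs, attach one free orbit of $1$-handles $D^1\times D^{d-1}$ joining different components. The result $K$ is connected, because $H$ permutes the components $2$-transitively. Attach the same handles to $r$ copies of $X_1$ to obtain $X$.

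The space $K$ is aspherical. Its fundamental group is a free product of $r$ copies of $\mathbb Z^m\rtimes\langle g\rangle$ and a free group, and the centralizer of $g$ in it is $\langle g\rangle$. The action of $\mathcal D\times J$ extends from $\widetilde K_0\times\mathbb R^m$ to $\widetilde K$. The space $\widetilde K$ is a tree of such pieces joined by freely permuted handles. So the fixed set of any involution in $\mathcal D\times J$ lies in $\widetilde K_0\times\mathbb R^m$.

We now use Davis's reflection trick [Da, Chapters 8, 10 and 11]. Triangulate $Z$ equivariantly and subdivide barycentrically. Color each vertex by the dimension of the simplex from which it comes. Let the *mirror* $Z^{(i)}$ be the union of the dual cells of the vertices of color $i$. The mirrors are $H$-invariant. For a space $Y\supset Z$ put
$$\mathcal R(Y)=\bigl((\mathbb Z/2)^d\times Y\bigr)\big/\bigl((a+e_i,y)\sim(a,y)\text{ for }y\in Z^{(i)}\bigr).$$
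Then $F=\mathcal R(X)$ is a closed manifold, homotopy equivalent to the finite $H$-complex $\mathcal K=\mathcal R(K)$.

Let $\widetilde Z\subset\widetilde K$ be the preimage of $Z$, and let $W$ be the right-angled Coxeter group of the flag complex $\widetilde Z$. The universal cover of $\mathcal K$ is the Davis complex $\mathcal U=(W\times\widetilde K)/\!\sim$, which is contractible. Moreover $\pi=W'\rtimes\pi_1K$, where $W'$ is the kernel of the coloring homomorphism $W\to(\mathbb Z/2)^d$. The group $\mathcal D\times J$ acts on $\mathcal U$ diagonally.

**Proposition 4.2.** *The tuple $(\mathcal K,G,w,g)$ is a regular dihedral datum, and $\pi$ has trivial center. For an involution $\iota=(\iota_0,q)\in G_0\times J$, we have $\ell(\iota)=\pm2$ if $\iota_0=\sigma$, and $\ell(\iota)=0$ if $\iota_0=\sigma\tau$.*

*Proof.* Two reduced words for an element of $W$ differ by interchanges of commuting letters, and distinct commuting letters have different colors. So the subword of each color is well defined. Consequently, an element fixed by a color-preserving automorphism of $\widetilde Z$ is a word in fixed vertices.

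Non-trivial elements of $\pi_1K$ fix no vertex, and hence no non-trivial element of $W$. It follows that $C_\pi(g)=\langle g\rangle$. It also follows that no non-trivial power of $g$ commutes with $W'$, so the center is trivial.

Let $\iota$ fix $[\omega,x]\in\mathcal U$, where $\omega$ is the unique shortest representative. Then $\iota$ fixes both $x$ and $\omega$. Hence $\mathcal U^\iota$ is the Davis complex with chamber $\widetilde K^\iota$ and with the Coxeter group $W^\iota$ of the full subcomplex $\widetilde Z^\iota$. The same holds for $\iota g$. If $w(\iota)=1$ and $\mathbb R^m_\pm$ are the eigenspaces of $q$, then
$$\widetilde K^\iota=D^k\times\mathbb R^m_+,\qquad\widetilde K^{\iota g}=D^k\times\mathbb R^m_- .$$
These are contractible manifolds with boundaries $\widetilde Z^\iota$ and $\widetilde Z^{\iota g}$. By Davis's theorem, $\mathcal U^\iota$ and $\mathcal U^{\iota g}$ are contractible manifolds. Their dimensions add up to $2k+m=d$.

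Their images in $\widetilde F=(W\times\widetilde X)/\!\sim$ lie in the chambers indexed by $W^\iota$ and $W^{\iota g}$. The images do not meet on a wall, because $\widetilde Z^\iota\cap\widetilde Z^{\iota g}=\emptyset$. Also $W^\iota\cap W^{\iota g}=1$. So $\ell(\iota)$ can be computed in the base chamber.

There it is the product of $\mathbb R^m_+\cdot\mathbb R^m_-=\pm1$ with the intersection number in $\widetilde X_0$ of two singular discs bounded by $A_{\iota_0}$ and $A_{\iota_0g}$. Since $\widetilde X_0$ is contractible, this intersection number is the linking number of the two spheres. Now apply Proposition 3.1(3). $\square$

## 5. Block bundles

In this section we replace bundles with fiber $\mathcal K$ by block bundles of manifolds. A map $f\colon M\to N$ to a triangulated manifold is a *block bundle* with fiber $F$ if, for each simplex $s$, there is a homeomorphism $f^{-1}(s)\cong F\times s$ respecting the preimages of all faces.

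We consider two situations.

- **(A)** The finite group $H$ acts on $(K,Z)$.
- **(B)** Here $k=2$ and $r=1$. The group $S^1$ acts on $(K',Z')=(K,Z)\times_{\mathbb Z/2}S^1$, with mirrors $Z^{(i)}\times_{\mathbb Z/2}S^1$.

In (B), Theorem 4.1(1) extends $\sigma|_Z$ to a homeomorphism of $X$ which corresponds under $\kappa$ to $\sigma$, up to homotopy relative to $Z$. Its mapping torus $X'$ is homotopy equivalent to $K'$ relative to $Z'$, and has virtually abelian fundamental group. We drop the primes in the next proposition.

**Proposition 5.1.** *Let $(K_N,Z_N)\to N$ be a bundle with structure group as in (A) or (B). There are a closed manifold $M$, a block bundle $f\colon M\to N$ with fiber $\mathcal R(X)$, and a homotopy equivalence $\mathcal R(K_N)\to M$ that commutes up to homotopy with the maps to $N$. The obstructions listed in Theorem 0.1(2) vanish for $f$.*

*Proof.* By induction over the simplices $s$ of $N$, we construct blocks $E_s\cong X\times s$ and compatible homotopy equivalences $h\colon K_s\to E_s$, equal to the identity on $Z_s$.

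Trivialize $(K_s,Z_s)=(K,Z)\times s$. A homotopy inverse of $\kappa$, followed by $h$, gives a block-preserving map $X\times\partial s\to E_{\partial s}$. Apply Theorem 4.1(1) to the proper faces of $s$ in order of increasing dimension. This deforms the map, preserving blocks and relative to $Z\times\partial s$, into a homeomorphism $\theta$. Attach $E_s=X\times s$ along $\theta$. Extend $h$ over $K_s$, relative to $Z_s$, by the homotopy extension property.

Extend the map to $N$ over $E_s$ by coning in the $s$-coordinate. It then agrees with the bundle projection on $Z_s$, and the preimage of $s$ is $E_s$.

Let $E$ be the union of the blocks. Over the closed star of a vertex, the bundle $K_N$ is trivial. The same argument over faces identifies $E$ there with the product of $X$ and the star, extending the trivialization of $Z_N$. Hence $M=\mathcal R(E)$ is a closed manifold and a block bundle with fiber $\mathcal R(X)$. The required equivalence is $\mathcal R(h)$. It commutes with the projections up to a linear homotopy in each simplex.

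The fiber transport of $\mathcal R(K_N)$ is by homeomorphisms of a finite complex, so $\Theta(f)=0$.

Compact ANRs have preferred simple structures satisfying the sum and product formulas [Ch]. By induction over simplices, the structure on $\mathcal R(K_N)$ is the one used in [FLS10] to define $\tau_{\rm fib}$. So $\tau_{\rm fib}(f)$ is represented, up to sign, by the torsion of $\mathcal R(h)$. Each $K_s\to E_s$ is simple, because $\operatorname{Wh}(\pi_1K)=0$. By the sum formula, $h$ and $\mathcal R(h)$ are simple.

Finally, replace the finite complex $\mathcal K$ of Section 4 by an invariant regular neighborhood in a representation. In both situations this gives a fiber homotopy equivalent bundle of compact manifolds with boundary. So the parametrized Wall obstruction vanishes [FLS10, Theorem 11.1]. $\square$

## 6. Proofs of the main theorems

**Lemma 6.1.** *The group $G=G_0\times J$ satisfies the group-theoretic hypotheses of Theorem 2.5.*

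*Proof.* Both $G$ and $\ker w=T\times J$ are generated by involutions.

Take as generators of $G$ a basis of the factor $G_0$, a basis $\{a_j\}$ of the first copy of $G_0$ in $J$, and the adjacent transpositions $s_i$. The standard presentation has two kinds of relators. The first kind is $(s_is_{i+1})^3$. The second kind consists of squares of elements of order two, namely of the generators, of products of two commuting generators, and of the elements $a_js_1a_{j'}s_1$.

Consider a central extension of $G$ by $\mathbb Z/2$ that splits over every subgroup of order two. Arbitrary lifts of the generators satisfy all relators of the second kind. Successively changing the lifts of $s_2,s_3,\dots$ by the central element arranges the remaining ones. So the extension splits. $\square$

*Proof of Theorem 0.1.* In each case we choose a bundle $K_N$ and apply Proposition 5.1. The manifold $M$ is aspherical, because its base and fiber are. Assertions (1) and (2) hold by that proposition. If (3) failed, then $\mathcal R(K_N)\to N$ would be fiber homotopy equivalent to a manifold bundle, and so would all its pullbacks. We rule this out.

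(a) Take $k=2$, $r=1$ and $m=d-4$. Then $G=H=\mathbb Z/2$, and $o=w^2$ by Proposition 4.2. Let $K_N$ be associated to the double cover classified by $y$. Since $y^2\ne0$, Theorem 2.5 applies.

(b) Choose an oriented plane bundle over $N$ with non-zero mod $2$ Euler class $e$. If $e$ is a square, use (a). Otherwise use situation (B) with $m=d-5$, and let $K_N$ be associated to the circle bundle $S$. Then $\mathcal R(K_N)=\mathcal K\times_{\mathbb Z/2}S$, and Theorem 2.6 applies.

(c) Take $k=3$ and $m=d-6\geq 2(r-1)$. Define $w'\in H^1(G_0)$ by $w'(\sigma)=w'(\tau)=1$, and pull it back to $G$. The class $ww'$ is non-zero on an involution $(\iota_0,q)$ exactly when $\iota_0=\sigma$. Hence $o=ww'$ by Proposition 4.2.

Choose $\phi\colon\pi_1N'\to G_0$ with $\phi^*w=y$ and $\phi^*w'=y'$. It induces a homomorphism $\pi_1N\to G_0\wr\Sigma_r=H$ whose restriction to $\pi_1N'$ lands in $G$ and has first component $\phi$. Let $K_N$ be the associated bundle. Over $N'$ we have $w=y\ne0$ and $o=yy'\neq0$, so Theorem 2.5 applies. $\square$

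We use the following result of Gottlieb [Go]. The monoid of self-homotopy equivalences of a finite aspherical complex with fundamental group $\pi$ has $\pi_0=\operatorname{Out}(\pi)$. Its fundamental group is identified with the center of $\pi$ by taking traces, and its higher homotopy groups vanish.

*Proof of Theorem 0.2.* (1) Take $F=\mathcal R(X)$ with $k=2$, $r=1$ and $m=d-4$. Extend $\sigma|_Z$ over $X$ as in Section 5 and reflect. This realizes the outer automorphism given by $\sigma$ by a homeomorphism.

Suppose that it is also realized by a homeomorphism whose square is isotopic to the identity. The mapping torus of that homeomorphism then extends from $\mathbb{RP}^1$ to a bundle over $\mathbb{RP}^2$. Since $\pi$ has trivial center, fibrations with fiber $F$ are determined by their monodromy in $\operatorname{Out}(\pi)$. So this bundle is fiber homotopy equivalent to $\mathcal K\times_{\mathbb Z/2}S^2$. This contradicts Theorem 2.5, because $w^2\ne0$ on $\mathbb{RP}^2$. In particular the outer automorphism is non-trivial, so it has order two.

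(2) Take $F=\mathcal R(X')$ from situation (B), with $m=d-5$. The circle action on $\mathcal K\times_{\mathbb Z/2}S^1\simeq F$ determines a central element of $\pi_1F$. Suppose it is the trace of a loop of homeomorphisms. Clutching with that loop gives a bundle over $S^2$ which is fiber homotopy equivalent to $\mathcal K\times_{\mathbb Z/2}S^3\to S^2$. This contradicts Theorem 2.6, since the mod $2$ Euler class of the Hopf bundle is not a square. $\square$

## 7. Sharpness and open questions

We first justify the claim about condition (c) made in the introduction. A group is *good* if it has the same cohomology with finite coefficients as its profinite completion. Examples are virtually polycyclic groups [Se, I.2.6] and fundamental groups of compact $3$-manifolds [AFW].

**Lemma 7.1.** *Let $N$ be closed and aspherical of dimension $n\geq2$, with good fundamental group. Then some finite cover of $N$ has classes $y,y'$ of degree one with $yy'\ne0$.*

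*Proof.* Since $H^n(N)\neq0$, the profinite completion of $\pi_1N$ has $2$-cohomological dimension at least two. So a Sylow $2$-subgroup has non-zero $H^2$, and hence so does some open subgroup [Se, I.3 and I.4]. By goodness, some finite cover $N_1$ has a non-zero class in $H^2(N_1)$ which dies in a finite regular cover $N_2\to N_1$.

The class survives in the odd-degree cover corresponding to a Sylow $2$-subgroup of the deck group. From there to $N_2$ there is a tower of double covers. At the step where the class dies, the Gysin sequence writes it as $yy'$. $\square$

**Remark 7.2.** The bounds $\dim N\ge2$ and $d\ge4$ cannot be lowered. A block bundle over $S^1$ is a mapping torus, so it fibers. For a closed aspherical manifold of dimension at most three, the homeomorphism group is weakly equivalent to the monoid of self-homotopy equivalences. This is classical in dimensions at most two. In dimension three it results from geometrization, the Smale conjecture, and the computation of diffeomorphism groups completed in [BK]. So every fibration with such a fiber is equivalent to a bundle.

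All our examples have finite monodromy in $\operatorname{Out}(\pi_1F)$. For such maps, Theorem 0.1 is sharp over bases without finite covers.

**Proposition 7.3.** *Let $N$ be a closed connected aspherical PL manifold whose fundamental group has no non-trivial finite quotient. A map satisfying the conclusion of Theorem 0.1 and having finite monodromy exists if and only if $b_2(N)>0$.*

*Proof.* If $b_2(N)>0$, apply case (b). Conversely, finite monodromy must be trivial. By Gottlieb's result, the fibration is then classified by an element of $H^2(N;A)$, where $A$ is the center of $\pi_1F$. Since $H_1(N;\mathbb Z)=0$, this group is $\operatorname{Hom}(H_2(N;\mathbb Z),A)$. As $A$ is torsion-free, it vanishes when $b_2(N)=0$. The fibration is then trivial. $\square$

The following questions are left open.

**Question 7.4.** Does the conclusion of Theorem 0.1 hold, for some $d$, over every closed aspherical PL manifold of dimension at least two?

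**Question 7.5.** Does it hold with $d=4$ over an orientable surface? This is the only case with $\dim N=2$ that is not settled above.

**Question 7.6.** Is there a block bundle of closed aspherical manifolds which fails to fiber over every finite cover of the base?

## References

[AFW] M. Aschenbrenner, S. Friedl, H. Wilton, *3-manifold groups*, EMS, 2015.

[BK] R. Bamler, B. Kleiner, Diffeomorphism groups of prime 3-manifolds, *J. Reine Angew. Math.* 806 (2024).

[Bi] R. Bieri, *Homological dimension of discrete groups*, Queen Mary College Mathematics Notes, 1976.

[BW] J. Block, S. Weinberger, On the generalized Nielsen realization problem, *Comment. Math. Helv.* 83 (2008).

[Br] G. Bredon, *Introduction to compact transformation groups*, Academic Press, 1972.

[CWY] S. Cappell, S. Weinberger, M. Yan, Closed aspherical manifolds with center, *J. Topol.* 6 (2013).

[Ch] T. A. Chapman, Simple homotopy theory for ANR's, *General Topology Appl.* 7 (1977).

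[Da] M. W. Davis, *The geometry and topology of Coxeter groups*, Princeton University Press, 2008.

[DH] J. F. Davis, J. A. Hillman, Aspherical manifolds with boundary, arXiv:2501.12509.

[DWW] W. Dwyer, M. Weiss, B. Williams, A parametrized index theorem for the algebraic $K$-theory Euler class, *Acta Math.* 190 (2003).

[FJ] F. T. Farrell, L. E. Jones, A topological analogue of Mostow's rigidity theorem, *J. Amer. Math. Soc.* 2 (1989).

[FLS10] F. T. Farrell, W. Lück, W. Steimle, Obstructions to fibering a manifold, *Geom. Dedicata* 148 (2010); arXiv:0901.1250.

[FLS18] F. T. Farrell, W. Lück, W. Steimle, Approximately fibering a manifold over an aspherical one, *Math. Ann.* (2018); arXiv:1603.07934.

[Go] D. H. Gottlieb, A certain subgroup of the fundamental group, *Amer. J. Math.* 87 (1965).

[KN] J. R. Klein, F. Naef, Poincaré complex diagonals and the Bass trace conjecture, arXiv:2208.06289.

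[KR] P. Kropholler, M. Roller, Relative ends and duality groups, *J. Pure Appl. Algebra* 61 (1989).

[O1] OpenAI, A PD4 group without an aspherical manifold model, preprint, 2026, github.com/openai/math.

[O2] OpenAI, Nonhomeomorphic closed aspherical four-manifolds with the same homotopy type, preprint, 2026, github.com/openai/math.

[Sa] M. Sakuma, On strongly invertible knots, in *Algebraic and topological theories*, Kinokuniya, 1986.

[Se] J.-P. Serre, *Galois cohomology*, Springer, 1997.

[St] W. Steimle, Obstructions to stably fibering manifolds, *Geom. Topol.* 16 (2012).
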